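\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\NN}{\mathscr N}
\newcommand{\CC}{\mathscr C}
\DeclareMathOperator{\Ad}{Ad}

\title[Rough singular integrals on homogeneous groups]
{A criterion for $L^2$ boundedness of rough singular integrals on
homogeneous groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition for the $L^2$ boundedness of a
homogeneous singular integral on an arbitrary homogeneous group, assuming
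only that the angular part $\Omega$ is integrable with mean zero. The
condition is that $\int\Omega\log\rho$ stay bounded as $\rho$ runs through
the subadditive homogeneous norms of the group. It follows that the operator
is bounded whenever its kernel has a bounded Euclidean Fourier transform; the
converse fails. We also prove $L^p$ estimates, $1<p<\infty$, for the maximal
singular integral when $\Omega$ is in the Hardy space $H^1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\HH$ be a homogeneous group of dimension $n\geq2$ and step $s$. We use
exponential coordinates, so that $\HH$ and its Lie algebra are both identified
with $\R^n$, $x^{-1}=-x$, and Lebesgue measure is a Haar measure. The dilations
$$A_tx=(t^{a_1}x_1,\dots,t^{a_n}x_n),\qquad 1=a_1\leq\dots\leq a_n,$$
are automorphisms; the choice $a_1=1$ is only a normalization of $t$. Let
$\Sigma$ be the Euclidean unit sphere and $\gamma=a_1+\dots+a_n$. If
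$x=A_t\theta$ with $\theta\in\Sigma$, we write $r(x)=t$ and $x'=\theta$. Then
$dx=t^{\gamma-1}\,dt\,dS(\theta)$ for a measure $dS$ on $\Sigma$ with a smooth
positive density.

We study the kernels
$$K(x)=\Omega(x')r(x)^{-\gamma},\qquad L(x)=h(r(x))K(x),\qquad
\Omega\in L^1(\Sigma).$$
The radial factor belongs to the class $\Lambda_1^\eta$ of Sato \cite{S}, with
a fixed $\eta\in(0,1)$. This means that
$$\|h\|=\sup_{R>0}\int_R^{2R}|h(t)|\,\frac{dt}t+\sup_{0<|u|<R/2}
\Big(\frac R{|u|}\Big)^\eta\int_R^{2R}|h(t-u)-h(t)|\,\frac{dt}t$$
is finite. The main case is $h=1$. Put
$$T_{\epsilon,N}f(x)=\int_{\epsilon<r(y)<N}f(xy^{-1})L(y)\,dy,\qquad
T_*f=\sup_{0<\epsilon<N}|T_{\epsilon,N}f|.$$
If $\int\Omega\,dS=0$ and $f\in C_0^\infty$, then $T_{\epsilon,N}f$ has a limit
$Tf$ as $\epsilon\to0$ and $N\to\infty$. Operator norms refer to $L^2$ unless
otherwise stated.

For which $\Omega$ is $T$ bounded? For Euclidean convolution, isotropic
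dilations and $h=1$, the $L^2$ question is settled by the classical formula
\begin{equation}\label{cz}
\widehat K(\xi)=\int_\Sigma\Omega(\theta)\Big(\log\frac1{|\xi\cdot\theta|}
-\frac{\pi i}2\operatorname{sgn}(\xi\cdot\theta)\Big)\,dS(\theta).
\end{equation}
It lies behind the $L\log L$ condition of Calder\'on and Zygmund \cite{CZ},
the $H^1$ condition of Connett \cite{Co} and Ricci and Weiss \cite{RW}, and the
conditions of Grafakos and Stefanov \cite{GS}.

On general homogeneous groups, Knapp and Stein \cite{KS} treated smooth kernels
by almost orthogonality, and Christ \cite{Ch} and Ricci and Stein \cite{RS}
treated kernels on curves and analytic submanifolds. Tao \cite{T} proved $L^p$
and weak type $(1,1)$ bounds for $\Omega\in L\log L$. Under the same condition
on $\Omega$, Sato \cite{S} obtained $L^p$ bounds with radial factors and for
$T_*$. See \cite{FL,CFL} for later weighted and fractional results. These
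theorems give sufficient conditions, and we know of no earlier substitute for
\eqref{cz} on such groups. The purpose of this paper is to provide one.

Let $\NN$ be the set of all continuous functions $\rho$ on $\HH$ that are
positive away from the origin and satisfy
$$\rho(A_tx)=t\rho(x),\qquad \rho(x^{-1})=\rho(x),\qquad
\rho(xy)\leq\rho(x)+\rho(y).$$
Thus $\rho(x^{-1}y)$ runs through the left invariant homogeneous distances.
Any two of them are comparable, but not uniformly so. Define
$$\CC(L)=\sup_{\rho\in\NN}\ \sup_{\epsilon>0}
\Big|\int_{r(x)>\epsilon,\ \rho(x)\leq1}L(x)\,dx\Big|.$$
Finiteness of $\CC(L)$ is the usual cancellation condition, imposed for all of
these distances at once.

\begin{theorem}\label{t1}
Let $\Omega\in L^1(\Sigma)$ and $h\in\Lambda_1^\eta$. The operators
$T_{\epsilon,N}$ are uniformly bounded on $L^2(\HH)$ if and only if
$\CC(L)<\infty$. More precisely,
$$\CC(L)-C\|h\|\|\Omega\|_1\leq\sup_{\epsilon,N}\|T_{\epsilon,N}\|
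\leq4\CC(L)+C\|h\|\|\Omega\|_1,$$
where $C$ depends only on the homogeneous group and on $\eta$.
\end{theorem}

When $h=1$ we can determine the norm up to an error of the size of the
imaginary term in \eqref{cz}.

\begin{theorem}\label{t2}
Let $h=1$ and let $\Omega\in L^1(\Sigma)$ be real valued with
$\int\Omega\,dS=0$. Then $T$ is bounded on $L^2(\HH)$ if and only if
$$[\Omega]=\sup_{\rho\in\NN}
\Big|\int_\Sigma\Omega(\theta)\log\rho(\theta)\,dS(\theta)\Big|<\infty,$$
and in that case $\big|\,\|T\|-[\Omega]\,\big|\leq C\|\Omega\|_1$.
\end{theorem}

For complex $\Omega$ the same criterion follows by taking real and imaginary
parts.

The criterion can also be read off from the Lie algebra. Let
$\mathscr A=\{a_1,\dots,a_n\}$. For $a\in\mathscr A$ let $V_a$ be the subspace
on which $A_t=t^a$, and let $x^{(a)}$ be the component of $x$ in $V_a$. Denote
by $\NN_0$ the set of functions
$$\rho(x)=\max_{a\in\mathscr A}\|x^{(a)}\|_a^{1/a},$$
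where the $\|\cdot\|_a$ are norms on the spaces $V_a$ such that
$$\|[X,Y]\|_{a+b}\leq\|X\|_a\|Y\|_b\qquad
(X\in V_a,\ Y\in V_b,\ a+b\in\mathscr A).$$
We shall see that \emph{Theorems \ref{t1} and \ref{t2} also hold with $\NN_0$
in place of $\NN$}. For given dilations, $\NN_0$ is largest when the group is
abelian. So the Euclidean Fourier transform controls $T$, although it does not
diagonalize it.

\begin{theorem}\label{t3}
Under the hypotheses of Theorem $\ref{t1}$,
$$\sup_{\epsilon,N}\|T_{\epsilon,N}\|\leq4\sup_{\epsilon,N,\xi}
\Big|\int_{\epsilon<r(x)<N}L(x)e^{-ix\cdot\xi}\,dx\Big|+C\|h\|\|\Omega\|_1.$$
Under the hypotheses of Theorem $\ref{t2}$,
$\|T\|\leq\|(\mathrm{p.v.}\,K)^\wedge\|_\infty+C\|\Omega\|_1$.
\end{theorem}

Every $L^2$ theorem for Euclidean convolution with these kernels therefore
holds on every homogeneous group with the same dilations. The converse fails
already on the Heisenberg group (Remark \ref{ex}).

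The restriction to $L^2$ is essential above: even in the Euclidean case, $L^2$
boundedness of $T$ does not imply boundedness on every $L^p$, $1<p<\infty$
\cite{GHR}. For these spaces we extend the $H^1$ condition. An \emph{atom} is a
function $\mathfrak a$ on $\Sigma$ with $\int\mathfrak a\,dS=0$ that is
supported in a cap $\{|\theta-\theta_0|<\kappa\}$, $0<\kappa\leq3$, and
satisfies $|\mathfrak a|\leq\kappa^{1-n}$. The space $H^1(\Sigma)$ consists of
the sums $\sum c_k\mathfrak a_k$ with $\sum|c_k|<\infty$, normed by the infimum
of $\sum|c_k|$. It properly contains the functions of mean zero in
$L\log L(\Sigma)$.

\begin{theorem}\label{t4}
If $\Omega\in H^1(\Sigma)$, $h\in\Lambda_1^\eta$ and $1<p<\infty$, then
$$\|T_*f\|_p\leq C_p\|h\|\|\Omega\|_{H^1}\|f\|_p.$$
In particular, $T$ is bounded on $L^p(\HH)$.
\end{theorem}

For $h\in\Lambda_1^\eta$ this improves Theorems 2 and 4 of \cite{S}, which also
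cover a limiting class of radial factors not considered here. For Euclidean
convolution see \cite{FP,CDF}.

The upper bound in Theorem \ref{t1} is the main difficulty. Up to a bounded
error, the part of the operator carried by the orbit $\{A_t\theta\}$ is, for
$h=1$, a multiple of a self-adjoint operator $H_\theta$. If the $H_\theta$
commuted, their joint spectral resolution would give a formula like \eqref{cz}.
We show instead that their double commutators are uniformly bounded. Hence
localizing a function in the spectrum of one $H_\theta$, to an interval of
length $R$, changes the expected value of each of the others by only
$O(R^{-2})$. We localize with respect to $8^k$ random points $\theta$ at
resolution $4^k$, for $k=0,1,2,\dots$, at a bounded total cost. A combinatorial
argument shows that the resulting function is, on average over $\theta$,
concentrated in a bounded part of the spectrum of $H_\theta$. The location of
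that part is given by the logarithm of a single element of $\NN_0$.

Several ingredients come from elsewhere. The lifting to free groups and the
smoothing lemma follow \cite{Ch,RS}, and the commutator estimate is related to
the multiparameter theory of \cite{RS2}. The localization step is von Neumann's
model of an approximate measurement \cite{N}. The combinatorial argument uses
the weighted majority method of Littlestone and Warmuth \cite{LW}, with the
sample points known in advance as in \cite{KK}. Conditioning on random
observations is also the idea behind the pinning lemma of \cite{M}.

Section 2 contains two preliminary lemmas and Section 3 the commutator
estimates. In Section 4 we attach an element of $\NN_0$ to each unit vector of
$L^2$, and in Section 5 we carry out the localization. Theorems
\ref{t1}--\ref{t3} are proved in Section 6 and Theorem \ref{t4} in Section 7.
From now on $\|h\|\leq1$. Constants depend only on $\HH$, its dilations and
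$\eta$, unless another dependence is indicated.

\section{Preliminary results}

The first lemma is Guivarc'h's construction \cite{G}. We need its uniformity.

\begin{lemma}\label{guiv}
For each $\rho\in\NN_0$ there is $\tilde\rho\in\NN$ with
$C^{-1}\rho\leq\tilde\rho\leq\rho$.
\end{lemma}

\begin{proof}
Let $\tilde\rho(x)=\max_ac_a\|x^{(a)}\|_a^{1/a}$, with $c_a\in(0,1]$ to be
chosen in increasing order of $a$. By homogeneity it is enough to show that
$\tilde\rho(xy)\leq1$ when $\tilde\rho(x)=t$ and $\tilde\rho(y)=1-t$. By the
Campbell--Hausdorff formula, $(xy)^{(a)}-x^{(a)}-y^{(a)}$ is a fixed linear
combination of brackets of components of weights less than $a$, each involving
both $x$ and $y$. It vanishes if $a<2$. Otherwise its norm is at most
$C_at(1-t)$, where $C_a$ depends only on the $c_b$ with $b<a$. Choose
$c_a^aC_a\leq2$. Then $c_a^a\|(xy)^{(a)}\|_a$ is at most $t^a+(1-t)^a\leq1$ for
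$a<2$, and at most $t^2+(1-t)^2+2t(1-t)=1$ for $a\geq2$.
\end{proof}

The class $\NN_0$ is not empty, as we see by taking a large multiple of the
Euclidean norm on every $V_a$. It is closed under positive multiples and under
the maximum of two elements.

Let $G$ be a simply connected nilpotent Lie group, identified with its Lie
algebra $\mathfrak g$. We fix a Euclidean norm $|x|$ on it; when $G$ has
dilations, we take their eigenspaces to be orthogonal. Convolution of finite
measures on $G$ is written as a product, $\delta_x$ is the point mass at $x$,
and $1=\delta_0$. The image of $\sigma$ under a homomorphism $p$ is $p\sigma$.
For a unitary representation $\pi$ let $\pi(\sigma)=\int\pi(x)\,d\sigma(x)$, and
let $\sigma^*$ be the conjugate of the reflection of $\sigma$, so that
$\pi(\sigma^*)=\pi(\sigma)^*$. Put
$$\|\sigma\|_*=\sup_\pi\|\pi(\sigma)\|.$$
This norm is at most the total variation and does not increase under
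homomorphisms. We call $\sigma$ \emph{smoothing}, with exponent $\alpha>0$ and
constant $C$, if
$$\|(\delta_x-1)\sigma\|_*+\|\sigma(\delta_x-1)\|_*\leq C|x|^\alpha
\qquad(x\in G).$$

We quote the following fact (\cite[Proposition 2.1]{RS}; for the dependence on
$\psi$, use \cite[Proposition 7.2]{CNSW} and a partition of unity). Let $\Psi$
be a real analytic map from a connected open set $U\subset\R^m$ to $\R^d$ that
has rank $d$ at some point, and let $E\subset U$ be compact. Then there are
$\alpha,C>0$ such that, for all $\psi\in C^1$ supported in $E$, the image of
$\psi(u)\,du$ under $\Psi$ has a density $w$ with
\begin{equation}\label{holder}
\int|w(y+x)-w(y)|\,dy\leq C\|\psi\|_{C^1}|x|^\alpha .
\end{equation}

\begin{lemma}\label{smooth}
Let $U\subset\R^m$ be open and connected and let $E\subset U$ be compact. Let
$\Phi:U\to G$ be real analytic, and suppose that the vectors
$\partial_i\Phi(u)$, $u\in U$, span $\mathfrak g$ modulo
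$[\mathfrak g,\mathfrak g]$. If $\psi$ is supported in $E$, then the image
$\sigma$ of $\psi(u)\,du$ under $\Phi$ is smoothing with exponent $\alpha$ and
constant $C\|\psi\|_{C^1}$, where $\alpha$ and $C$ depend only on $G$, $\Phi$
and $E$.
\end{lemma}

\begin{proof}
For a string $u=(u_1,\dots,u_{2k})$ of points of $U$, let
$$\Psi(u)=\Phi(u_1)^{-1}\Phi(u_2)\cdots\Phi(u_{2k-1})^{-1}\Phi(u_{2k}).$$
Let $W(u)\subset\mathfrak g$ be the range of the differential of $\Psi$ at $u$,
left translated to the origin. For concatenated strings,
$$W(u,u')=\Ad(\Psi(u')^{-1})W(u)+W(u').$$
Choose $u^0$, among strings of all even lengths, with $\dim W(u^0)$ maximal.
Then $W(u,u^0)=W(u^0)$, so every $W(u)$ lies in $W=\Ad(\Psi(u^0))W(u^0)$. In
particular $W(u^0)=W$. Since $W(u^0,u)\subset W$, the map $\Psi$ takes values in
the closed subgroup $\{x:\Ad(x)W=W\}$. The Lie algebra of this subgroup thus
contains $W(u^0)=W$, so $W$ is a subalgebra. By hypothesis
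$W+[\mathfrak g,\mathfrak g]=\mathfrak g$, and nilpotency gives $W=\mathfrak g$.

Let $2k$ be the length of $u^0$ and assume $\|\psi\|_{C^1}=1$. Then
$w=(\sigma^*\sigma)^k$ satisfies \eqref{holder}. Approximating $w$ by a
Euclidean mollification at scale $t\leq1$, we get
$$\|w(\delta_x-1)\|_1\leq C(t^\alpha+t^{-\dim G-1}|x|)\qquad(|x|\leq1).$$
For a suitable $t$ this is bounded by a positive power of $|x|$. If $v$ is a
unit vector and $v'=(\pi(x)-1)v$, the spectral theorem and H\"older's inequality
give
$$\|\pi(\sigma)v'\|^2\leq\|v'\|^{2-2/k}\langle\pi(w)v',v'\rangle^{1/k}
\leq4\|w(\delta_x-1)\|_1^{1/k}.$$
This bounds $\sigma(\delta_x-1)$, the case $|x|>1$ being trivial. For
$(\delta_x-1)\sigma$, apply the result to $-\Phi$ and take adjoints.
\end{proof}

Suppose that $G$ has dilations $A_t$ with all weights at least $1$. We call a
sequence of measures $\{\tau_j\}_{j\in\Z}$ \emph{admissible} if the measures
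$A_{2^{-j}}\tau_j$ are supported in a fixed compact set, have bounded total
variation, and are smoothing with a fixed exponent $\alpha$ and a fixed
constant. If moreover each $\tau_j$ has integral zero, then
$\tau_j=\int(\delta_x-1)\,d\tau_j(x)$, and hence
\begin{equation}\label{orth}
\|\tau_j^*\tau_k\|_*+\|\tau_j\tau_k^*\|_*\leq C2^{-\alpha|j-k|}.
\end{equation}

\section{$L^2$ estimates}

Let $\F$ be the free nilpotent Lie group of step $s$ on generators $X_a$,
$a\in\mathscr A$, with dilations $A_tX_a=t^aX_a$. For $\theta\in\Sigma$ let
$p_\theta:\F\to\HH$ be the homomorphism with $p_\theta X_a=-\theta^{(a)}$. It
maps the curve $\Gamma(t)=\sum_at^aX_a$ to $(A_t\theta)^{-1}$.

Fix a probability density on $\F$ of the form $\phi=\beta^*\beta$, where
$0\leq\beta\in C_0^\infty(\F)$, and let $\phi_j=A_{2^j}\phi$. In Sections 3--6,
$\pi$ is the representation $\pi(y)f(x)=f(xy)$ on $L^2(\HH)$. Define
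$$P_j^\theta=\pi(p_\theta\phi_j).$$
By the form of $\phi$ and its smoothness,
\begin{equation}\label{nested}
0\leq P_j^\theta\leq1,\qquad
\|(1-P_j^\theta)P_k^\theta\|\leq C2^{j-k}\quad(j<k).
\end{equation}
Choose $0\leq\psi\in C_0^\infty((1/2,2))$ with $\sum_j\psi(2^{-j}t)=1$ for
$t>0$, and set
$$\sigma_j=\int_0^\infty\delta_{\Gamma(t)}h(t)\psi(2^{-j}t)\,\frac{dt}t,\qquad
h_j=\int_0^\infty h(t)\psi(2^{-j}t)\,\frac{dt}t .$$
Note that $|h_j|\leq2$.

\begin{lemma}\label{reduce}
The sequence $\{\sigma_j\}$ is admissible. If $I=\{j:\epsilon<2^j<N\}$ and
$$S_I=\int_\Sigma\Omega(\theta)\sum_{j\in I}h_jP_j^\theta\,dS(\theta),$$
then $\|T_{\epsilon,N}-S_I\|\leq C\|\Omega\|_1$.
\end{lemma}

\begin{proof}
Mollify $h(2^jt)\psi(t)/t$ at a small scale $u$. The error is $O(u^\eta)$ in
$L^1$, and the mollified function has $C^1$ norm $O(u^{-2})$. Lemma \ref{smooth}
applies to $\Gamma$, because the functions $t^{a-1}$ are linearly independent.
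Taking $u$ to be a small power of $|x|$, we see that the $A_{2^{-j}}\sigma_j$
are uniformly smoothing.

Now \eqref{orth} holds for $\tau_j=\sigma_j-h_j\phi_j$, so
$\|\sum_{j\in I}\tau_j\|_*\leq C$ by the Cotlar--Stein lemma. Apply
$\pi\circ p_\theta$ and integrate against $\Omega\,dS$. It remains to replace
$\sum_{j\in I}\psi(2^{-j}r)$ by the sharp cutoff, which changes the kernel by
$O(\|\Omega\|_1)$ in $L^1$.
\end{proof}

\begin{lemma}\label{comm}
Let $B=\sum_jb_jP_j^\theta$ and $B'=\sum_kb_k'P_k^{\theta'}$ be finite sums with
$|b_j|,|b_k'|\leq1$ and $\theta,\theta'\in\Sigma$. Then
$$\|[B',B]\|+\|[B',[B',B]]\|\leq C.$$
\end{lemma}

\begin{proof}
We work on the free nilpotent group of step $s$ with generators $X_a,Y_a$,
$a\in\mathscr A$. It contains two copies of $\F$; let $\mu_j$ and $\nu_j$ be the
corresponding copies of $\phi_j$. The homomorphism $X_a\mapsto-\theta^{(a)}$,
$Y_a\mapsto-\theta'^{(a)}$, followed by $\pi$, takes $\mu_j$ to $P_j^\theta$ and
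$\nu_k$ to $P_k^{\theta'}$.

Let $D_{j,k}$ be the automorphism $X_a\mapsto2^{ja}X_a$, $Y_a\mapsto2^{ka}Y_a$,
and write $\sigma_{j,k}=D_{j,k}\sigma$. Let $\mathfrak n$ be the ideal spanned by
the brackets of generators that contain both an $X$ and a $Y$. The two copies of
$\F$ commute modulo $\mathfrak n$. With $C_0=sa_n$ we have
\begin{equation}\label{shrink}
|D_{-l,m}z|\leq2^{-l+C_0m}|z|\qquad(z\in\mathfrak n,\ l,m\geq0).
\end{equation}
By Lemma \ref{smooth}, $\mu_0\nu_0$ and its adjoint $\nu_0\mu_0$ are smoothing
with some exponent $\alpha\leq1$.

For $R\geq2$, say that a measure $\sigma$ is of \emph{class $R$} if it is
supported in $\{|x|\leq R\}$, has total variation at most $R$, is smoothing with
exponent $\alpha$ and constant $R$, and has image zero in the quotient by
$\mathfrak n$. Then $\sigma^*$ is also of class $R$. We claim that, with
$\alpha'=\alpha/(C_0+1)$,
\begin{equation}\label{local}
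\|(1-\mu_{-l})\sigma\|_*+\|(1-\nu_{-l})\sigma\|_*
+\|\mu_l\sigma\|_*+\|\nu_l\sigma\|_*\leq CR^C2^{-\alpha'l}\qquad(l\geq0).
\end{equation}
The first two terms are $O(R2^{-\alpha l})$, since $\sigma$ is smoothing. For the
third, let $q(x)$ be the orthogonal projection of $x$ on $\mathfrak n^\perp$. It
depends only on the coset of $x$, so the image of $\sigma$ under $q$ is zero.
Write $x=z(x)q(x)$. Then $z(x)\in\mathfrak n$, $|z(x)|\leq CR^C$ on the support
of $\sigma$, and
$$\sigma=\int(\delta_{z(x)}-1)\delta_{q(x)}\,d\sigma(x).$$
Since $\mu_l\nu_{-m}=D_{l,-m}(\mu_0\nu_0)$, we obtain from \eqref{shrink}
$$\|\mu_l\sigma\|_*\leq\|(1-\nu_{-m})\sigma\|_*+\|\mu_l\nu_{-m}\sigma\|_*
\leq CR^C\big(2^{-\alpha m}+2^{\alpha(C_0m-l)}\big).$$
Take $m=\lfloor l/(C_0+1)\rfloor$. The fourth term is treated symmetrically, and
\eqref{local} follows.

Next insert $\mu_l+(1-\mu_l)$ between the factors of
$\sigma_{j,k}^*\sigma_{j',k'}$, with $l$ midway between $j$ and $j'$. By
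\eqref{local}, after rescaling, each of the two pieces makes one of the factors
small. The same can be done with $\nu_l$ and $k,k'$, and with $\sigma^*$ in place
of $\sigma$. Thus
$$\|\sigma_{j,k}^*\sigma_{j',k'}\|_*+\|\sigma_{j,k}\sigma_{j',k'}^*\|_*
\leq CR^C2^{-\alpha'\max(|j-j'|,|k-k'|)/2}.$$
If $\|\sigma\|_*\leq t$, each product also has norm at most $t^2$. The
Cotlar--Stein lemma therefore gives, for finite sums with $|c_{j,k}|\leq1$,
\begin{equation}\label{two}
\Big\|\sum_{j,k}c_{j,k}\sigma_{j,k}\Big\|_*\leq Ct\log^2(R+1/t).
\end{equation}

The measure $\omega=[\nu_0,\mu_0]$ is of class $C$, and $[B',B]$ is the image of
$\sum b_jb_k'\omega_{j,k}$. So \eqref{two} bounds the first commutator. The second
is the image of
$$\sum_{l\in\Z}\sum_{j,k}b_jb_k'b_{k+l}'\,(\omega^l)_{j,k},\qquad
\omega^l=[\nu_l,\omega]=[\nu_l-1,\omega].$$
By \eqref{local} for $\omega$ and $\omega^*$, we have
$\|\omega^l\|_*\leq C2^{-\alpha'|l|}$. Also, $\omega^l$ is of class $C2^{C|l|}$.
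To check that it is smoothing with such a constant, use
$$(\delta_x-1)\delta_y=\delta_y(\delta_{y^{-1}xy}-1),\qquad
|y^{-1}xy|\leq C(1+|y|)^s|x|.$$
Hence \eqref{two} bounds the second commutator by
$C\sum_l2^{-\alpha'|l|}(1+|l|)^2$.
\end{proof}

\section{Norm functions attached to vectors}

\begin{lemma}\label{gauge}
There are constants $c_0\in(0,1/2)$ and $C$ such that, to each unit vector
$v\in L^2(\HH)$, we can attach $\rho_v\in\NN_0$ with the following properties
for all $\theta\in\Sigma$ and $j\in\Z$:
\begin{enumerate}
\item if $2^j\rho_v(\theta)<1$, then $\langle P_j^\theta v,v\rangle\geq1/2$;
\item if $\langle P_j^\theta v,v\rangle\geq1-c_0$, then
$2^j\rho_v(\theta)\leq C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d(x)=\|\pi(x)v-v\|_2$ and $D(x)=\sup_{|t|\leq1}d(tx)$. Then
$d(xy)\leq d(x)+d(y)$. A free nilpotent Lie group with generators $Z_i$ is
generated by the compact symmetric set $\bigcup_i\{tZ_i:|t|\leq1\}$. By Baire's
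theorem, every compact subset lies in some power of this set. Applying this to
the free group on two generators, we get
\begin{equation}\label{D}
D(x+y)+D([x,y])\leq C(D(x)+D(y))\qquad(x,y\in\HH).
\end{equation}

For a small constant $c>0$, let $E$ be the set of $x\in\bigcup_aV_a$ with
$D(x)\leq c$. Let $B_a$ be the convex hull of all elements of $E$, and all
iterated brackets of elements of $E$, that lie in $V_a$. It is a symmetric convex
neighborhood of $0$ in $V_a$, and $[B_a,B_b]\subset B_{a+b}$ for
$a+b\in\mathscr A$. Brackets of length greater than $s$ vanish, so \eqref{D} and
Carath\'eodory's theorem give $D\leq Cc$ on $B_a$. Since $d(x)\to\sqrt2$ as
$x\to\infty$, the set $B_a$ is bounded if $c$ is small. The Minkowski functionals
of the $B_a$ therefore define an element $\rho_v$ of $\NN_0$.

If $2^j\rho_v(\theta)<1$, then $2^{ja}\theta^{(a)}\in B_a$ for all $a$. Each
point in the support of $p_\theta\phi_j$ is a product of boundedly many elements
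$t2^{ja}\theta^{(a)}$ with $|t|\leq1$. Thus $\|P_j^\theta v-v\|_2\leq Cc$, and
(1) holds once $c$ is fixed small enough.

Put $c_0=c^2/16$. The hypothesis of (2) implies $\|v-P_j^\theta v\|_2\leq c/4$,
because $0\leq P_j^\theta\leq1$. Since $\phi$ is smooth, it follows that
$d(t2^{ja}\theta^{(a)})\leq c/2+C|t|$. So a fixed positive multiple of
$2^{ja}\theta^{(a)}$ belongs to $E$ for every $a$, which proves (2).
\end{proof}

For the rest of this section and in Section 5, fix an interval
$I=\{j_0+1,\dots,j_0+J\}$ of integers. No constant will depend on $I$. Put
$$H_\theta=\sum_{j\in I}P_j^\theta,\qquad
\lambda(\rho,\theta)=\#\{j\in I:2^j\rho(\theta)\leq1\}.$$
For a unit vector $v$, let $m_{v,\theta}$ be the spectral measure of $H_\theta$
at $v$. It is a probability measure on $[0,J]$, and we measure its spread by
$$\Delta(v,\theta)=\iint|t-t'|\,dm_{v,\theta}(t)\,dm_{v,\theta}(t').$$

\begin{lemma}\label{spec}
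Let $v$ be a unit vector, $\theta\in\Sigma$ and $c_1=c_0/4$.
\begin{enumerate}
\item If $R\geq1$, $y\in\R$ and $m_{v,\theta}(\{t:|t-y|>R\})\leq c_1$, then
$|\lambda(\rho_v,\theta)-y|\leq CR$.
\item We have
$$\sum_{j\in I}\big|\langle P_j^\theta v,v\rangle
-\mathbf 1_{\{2^j\rho_v(\theta)\leq1\}}\big|\leq C(1+\Delta(v,\theta)).$$
\end{enumerate}
\end{lemma}

\begin{proof}
We drop $\theta$ from the notation and write $\lambda=\lambda(\rho_v,\theta)$.
For an integer $k\in[0,J]$, let
$$H^+=\sum_{k<i\leq J}P_{j_0+i},\qquad H^-=\sum_{0<i\leq k}(1-P_{j_0+i}).$$
These operators are nonnegative, $H-k=H^+-H^-$, and $\|H^-H^+\|\leq C$ by
\eqref{nested}. Hence $(H^++H^-)^2\leq(H-k)^2+C$. The square root is operator
monotone, so
\begin{equation}\label{abs}
H^++H^-\leq|H-k|+C.
\end{equation}

To prove (1), let $w$ be the spectral projection of $v$ on $[y-R,y+R]$. Then
$\|v-w\|_2^2\leq c_1$. As $w\neq0$, we can choose $k$ with $|k-y|\leq R+1$, and
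\eqref{abs} gives $\langle H^\pm w,w\rangle\leq CR$. Let
$l=\lceil CR/c_1\rceil$.

If $k+l\leq J$, there is $i\in(k,k+l]$ with
$\langle P_{j_0+i}w,w\rangle\leq c_1$. Then
$\langle P_{j_0+i}v,v\rangle\leq4c_1<1/2$, and Lemma \ref{gauge}(1) gives
$\lambda\leq k+l$. This inequality is trivial if $k+l>J$. Similarly, if
$k\geq l$, there is $i\in(k-l,k]$ with
$\langle(1-P_{j_0+i})v,v\rangle\leq4c_1=c_0$, and Lemma \ref{gauge}(2) gives
$\lambda\geq k-l-C$. This is trivial if $k<l$. So (1) holds.

For (2), take $y=\langle Hv,v\rangle$, so that
$\int|t-y|\,dm_v(t)\leq\Delta$. By Chebyshev's inequality, (1) applies with
$R=1+\Delta/c_1$. Hence $\int|t-\lambda|\,dm_v(t)\leq C(1+\Delta)$. The sum in
(2) equals $\langle(H^++H^-)v,v\rangle$ for $k=\lambda$, so \eqref{abs}
completes the proof.
\end{proof}

\section{Localization}

Lemma \ref{spec} is useful only when the spread is small. We now show that any
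vector can be replaced, at a bounded cost, by a random vector whose average
spread is bounded.

\begin{proposition}\label{loc}
Let $f\in L^2(\HH)$ be a unit vector and let $\mu$ be a Borel probability measure
on $\Sigma$. There is a random unit vector $v\in L^2(\HH)$ such that
\begin{gather}
\sum_{j\in I}\big|\E\langle P_j^\theta v,v\rangle
-\langle P_j^\theta f,f\rangle\big|\leq C
\quad\text{for every }\theta\in\Sigma,\label{a}\\
\E\int_\Sigma\Delta(v,\theta)\,d\mu(\theta)\leq C.\label{b}
\end{gather}
The constant $C$ is independent of $f$, $\mu$ and $I$.
\end{proposition}

The proof needs a deterministic lemma. It says that a sequence close to
$\lambda(\rho,\theta_i)$, for an unknown $\rho$, can be predicted term by term
with few mistakes.

\begin{lemma}\label{pred}
Let $\theta_1,\dots,\theta_M\in\Sigma$ and $R\geq1$. There are Borel functions
$\hat y_i=\hat y_i(y_1,\dots,y_{i-1})$, $1\leq i\leq M$, such that for all
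$y\in\R^M$ and $\rho\in\NN_0$,
$$\#\{i:|y_i-\hat y_i|>CR\}\leq C\log(2M)
+C\,\#\{i:|y_i-\lambda(\rho,\theta_i)|>R\}.$$
\end{lemma}

\begin{proof}
Call a sequence $(l_i,u_i)_{i\leq M}$, with $l_i\in\{1,\dots,n+2\}$ and
$u_i\in\R$, a \emph{pattern}. We first find a set $\mathscr T$ of at most
$(2M)^C$ patterns with the following property: for each $\rho\in\NN_0$ there are
a pattern in $\mathscr T$ and real numbers $z_l$ such that
\begin{equation}\label{pattern}
|\lambda(\rho,\theta_i)-u_i-z_{l_i}|\leq C_1\qquad(1\leq i\leq M).
\end{equation}

For each $a$, select from $\theta_1^{(a)},\dots,\theta_M^{(a)}$ a basis $\{w_l\}$
of their span for which the vectors $w_l/\|w_l\|_a$ have determinant of largest
modulus. If $\theta_i^{(a)}=\sum_l\beta_{il}w_l$, Cramer's rule and the triangle
inequality give
$$\max_l|\beta_{il}|\|w_l\|_a\leq\|\theta_i^{(a)}\|_a
\leq n\max_l|\beta_{il}|\|w_l\|_a.$$
Number the vectors selected for all $a$ by $l=1,\dots,n'$, where $n'\leq n$, and
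let $a(l)$ be the weight of $w_l$. Put
$$u_{il}=-a(l)^{-1}\log_2|\beta_{il}|\in(-\infty,\infty],\qquad
z_l=-a(l)^{-1}\log_2\|w_l\|_{a(l)}-j_0.$$
Up to a bounded error, $\lambda(\rho,\theta_i)$ is the point of $[0,J]$ nearest
to $\min_{l\leq n'}(u_{il}+z_l)$. Add two indices with $u_{il}=0$, setting
$z_{n'+1}=0$ and $z_{n'+2}=J$. That nearest point is then $u_{il_i}+z_{l_i}$,
where $l_i$ is determined by the order relations among the numbers $u_{il}+z_l$.

There are at most $M^n$ choices of the bases, and they determine the $u_{il}$.
The order relations, for all $i$, then depend only on the position of each
difference $z_l-z_{l'}$ relative to at most $M$ given numbers. This leaves at
most $(2M+1)^{(n+2)^2}$ possibilities, and \eqref{pattern} follows with
$u_i=u_{il_i}$.

Each pattern makes a guess for $y_i$, namely $u_i+y_{i'}-u_{i'}$, where $i'$ is
the last index before $i$ with $l_{i'}=l_i$. If there is no such index, it
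guesses $0$. Call a guess wrong if it differs from $y_i$ by more than
$2(R+C_1)$. Let $b$ be the number of $i$ with $|y_i-\lambda(\rho,\theta_i)|>R$.
The pattern in \eqref{pattern} is wrong at most $n+2+2b$ times.

Give each pattern in $\mathscr T$ the initial weight $1$, and halve its weight
after each wrong guess. Let $\hat y_i$ be the least weighted median of the
guesses for $y_i$. Whenever $\hat y_i$ is wrong, so are patterns carrying at
least half of the weight, and the total weight is multiplied by at most $3/4$.
If this happens $k$ times, then
$$2^{-(n+2+2b)}\leq(3/4)^k\,\#\mathscr T,$$
which is the required bound for $k$.
\end{proof}

\begin{proof}[Proof of Proposition $\ref{loc}$]
Fix a real even $\chi\in C_0^\infty((-1,1))$ with $\int\chi^2=1$. For
$\theta'\in\Sigma$ and $R\geq1$, let
$$Z_y=R^{-1/2}\chi\big((H_{\theta'}-y)/R\big),\qquad y\in\R,$$
so that $\int Z_y^2\,dy=1$. By a \emph{measurement} of a unit vector $w$ at
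$\theta'$ with resolution $R$ we mean the following: choose $y$ at random with
density $\|Z_yw\|_2^2$, and replace $w$ by $w'=Z_yw/\|Z_yw\|_2$. The spectral
theorem gives two facts.
\begin{enumerate}
\item[(i)] The measure $m_{w',\theta'}$ is supported in $[y-R,y+R]$.
\item[(ii)] The outcome $y$ has the law of $t+R\zeta$, where $t$ has law
$m_{w,\theta'}$ and $\zeta\in[-1,1]$ is independent of $t$ with density $\chi^2$.
\end{enumerate}

Let $B$ be a bounded operator. Plancherel's theorem in $y$ shows that
$$\E\langle Bw',w'\rangle=\int\langle BZ_yw,Z_yw\rangle\,dy
=\frac1{2\pi}\int|\hat\chi(u)|^2
\langle e^{iuH_{\theta'}/R}Be^{-iuH_{\theta'}/R}w,w\rangle\,du.$$
Expand the last inner product to second order in $u$. The linear term has
integral zero, so
\begin{equation}\label{dist}
|\E\langle Bw',w'\rangle-\langle Bw,w\rangle|
\leq CR^{-2}\|[H_{\theta'},[H_{\theta'},B]]\|.
\end{equation}

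Fix a smooth function $g:\R\to[0,1]$ that is $0$ on $[-1,1]$ and $1$ outside
$[-2,2]$. Lemma \ref{comm} and Duhamel's formula give
$\|[H_{\theta'},[H_{\theta'},e^{itH_\theta}]]\|\leq C(|t|+t^2)$. Applying Fourier
inversion to $1-g$ and using \eqref{dist}, we obtain
\begin{equation}\label{distg}
|\E\langle Bw',w'\rangle-\langle Bw,w\rangle|\leq\frac C{QR^2}
\quad\text{for }B=g\Big(\frac{H_\theta-c}Q\Big),\ Q\geq1,\ c\in\R.
\end{equation}
Define
$$q_Q(w,\theta)=\inf_{c\in\R}\int g\Big(\frac{t-c}Q\Big)\,dm_{w,\theta}(t),\qquad
q_Q(w)=\int_\Sigma q_Q(w,\theta)\,d\mu(\theta).$$
These are Borel functions, since $H_\theta$ is strongly continuous in $\theta$
and the infimum may be taken over rational $c$. By \eqref{distg},
\begin{equation}\label{distq}
\E\,q_Q(w')\leq q_Q(w)+CQ^{-1}R^{-2}.
\end{equation}

We now construct $v$. Start from $f$ and run through stages $k=0,1,\dots,k_*$,
where $4^{k_*}\geq J$. Stage $k$ consists of $8^k$ successive measurements with
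resolution $4^k$. Each is made at a point drawn from $\mu$ independently of the
past. Let $v$ be the final vector. Since $\sum_k8^k/16^k<\infty$, we get \eqref{a}
from \eqref{dist} and Lemma \ref{comm}, taking $B=\sum_{j\in I}\pm P_j^\theta$.

To prove \eqref{b}, consider stage $k$ and put $M=8^k$, $R=4^k$. Let $v_0$ be the
vector entering this stage, and let $\theta_i$, $y_i$, $v_i$, $1\leq i\leq M$, be
its points, outcomes and resulting vectors. For the moment, condition on $v_0$
and on all the $\theta_i$. By (i), $g((H_{\theta_i}-y_i)/R)v_i=0$. Applying
\eqref{distg} to the remaining measurements of the stage, we find
$$\E\big\langle g\big((H_{\theta_i}-y_i)/R\big)v_M,v_M\big\rangle
\leq CMR^{-3}=C/M.$$
So the expected number of $i$ for which this inner product exceeds $c_1$ is
bounded. For every other $i$, Lemma \ref{spec}(1) gives
$|y_i-\lambda(\rho_{v_M},\theta_i)|\leq CR$. Lemma \ref{pred}, used with a
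constant multiple of $R$, therefore yields
$$\sum_{i=1}^M\PP(|y_i-\hat y_i|>C_2R)\leq C(k+1).$$
Let $Q_k=(C_2+1)4^k$. Since $\hat y_i$ is determined by the earlier outcomes, (ii)
implies
$$q_{Q_k}(v_{i-1},\theta_i)\leq m_{v_{i-1},\theta_i}(\{t:|t-\hat y_i|>Q_k\})
\leq\PP\big(|y_i-\hat y_i|>C_2R\mid y_1,\dots,y_{i-1}\big).$$
Hence $\sum_i\E\,q_{Q_k}(v_{i-1},\theta_i)\leq C(k+1)$.

Now remove the conditioning. The point $\theta_i$ has law $\mu$ and is independent
of $v_{i-1}$. So for some $i$,
$$\E\,q_{Q_k}(v_{i-1})\leq C(k+1)8^{-k}.$$
By \eqref{distq}, all subsequent measurements together increase this expectation
by at most $C4^{-k}\sum_{l\geq k}2^{-l}\leq C8^{-k}$. Thus
\begin{equation}\label{tail}
\E\,q_{Q_k}(v)\leq C(k+1)8^{-k}\qquad(0\leq k\leq k_*).
\end{equation}
The set $\{|t-t'|>4Q\}$ has measure at most $2q_Q(v,\theta)$ with respect to
$m_{v,\theta}\times m_{v,\theta}$, and $|t-t'|\leq J$ on the support of this
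measure. Consequently
$$\Delta(v,\theta)\leq C+C\sum_{k=0}^{k_*}4^kq_{Q_k}(v,\theta).$$
Since $\sum_k(k+1)2^{-k}<\infty$, \eqref{b} follows from \eqref{tail}.
\end{proof}

\section{Proofs of Theorems 1, 2 and 3}

We may assume that $\|\Omega\|_1=1$. Let $\CC_0(L)$ and $[\Omega]_0$ be defined
with $\NN_0$ in place of $\NN$. By Lemma \ref{guiv} and polar coordinates,
$$\CC_0(L)\leq\CC(L)+C,\qquad[\Omega]_0\leq[\Omega]+C.$$
We prove the lower bounds for $\NN$ and the upper bounds for $\NN_0$. This gives
Theorems \ref{t1} and \ref{t2} for both classes. Write
$$F_{\epsilon,N}(\rho)=\int_{\epsilon<r(x)<N,\ \rho(x)\leq1}L(x)\,dx.$$

\begin{proof}[Proof of Theorem $\ref{t1}$]
Given $\rho\in\NN$, let
$$f=(1-\rho)_+,\qquad\varphi(y)=\|f\|_2^{-2}\int f(xy^{-1})f(x)\,dx.$$
Then $0\leq\varphi\leq1$, and $\varphi(y)=0$ if $\rho(y)\geq2$. Homogeneity gives
$\|f\|_1/\|f\|_2^2=(\gamma+2)/2$, and subadditivity gives
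$|f(xy^{-1})-f(x)|\leq\rho(y)$. So $1-\varphi\leq C\rho$, and
\begin{equation}\label{test}
\int|L|\,|\varphi-\mathbf 1_{\{\rho\leq1\}}|\,dy
\leq C\int_\Sigma|\Omega(\theta)|\,\rho(\theta)\int_0^{2/\rho(\theta)}|h(t)|
\,dt\,dS(\theta)\leq C.
\end{equation}
Since $\langle T_{\epsilon,N}f,f\rangle=\|f\|_2^2\int_{\epsilon<r<N}L\varphi\,dy$,
we get $|F_{\epsilon,N}(\rho)|\leq\|T_{\epsilon,N}\|+C$. Letting $N\to\infty$
proves the lower bound.

For the upper bound, let $I$ and $S_I$ be as in Lemma \ref{reduce}; we may assume
that $I$ is not empty. Given a unit vector $f$, apply Proposition \ref{loc} with
$d\mu=|\Omega|\,dS$. By Lemma \ref{reduce} and \eqref{a},
\begin{equation}\label{u1}
|\langle T_{\epsilon,N}f,f\rangle-\E\langle S_Iv,v\rangle|\leq C.
\end{equation}
The sum of the $h_j$ over $j\in I$ with $2^j\rho_v(\theta)\leq1$ differs by $O(1)$
from the integral of $h(t)/t$ over $\epsilon<t<N$, $t\rho_v(\theta)\leq1$. So Lemma
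\ref{spec}(2) gives
\begin{equation}\label{u2}
|\langle S_Iv,v\rangle-F_{\epsilon,N}(\rho_v)|
\leq C+C\int_\Sigma\Delta(v,\theta)\,d\mu(\theta).
\end{equation}
We have $|F_{\epsilon,N}(\rho_v)|\leq2\CC_0(L)$. Hence \eqref{u1}, \eqref{u2} and
\eqref{b} imply $|\langle T_{\epsilon,N}f,f\rangle|\leq2\CC_0(L)+C$. The norm of an
operator is at most twice its numerical radius, so the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{t2}$]
Now $h=1$ and $\int\Omega\,dS=0$, so
\begin{equation}\label{clip}
F_{\epsilon,N}(\rho)=\int_\Sigma\Omega\log\max(\rho,1/\epsilon)\,dS
-\int_\Sigma\Omega\log\max(\rho,1/N)\,dS.
\end{equation}
For small $\epsilon$ and large $N$ this equals $-\int\Omega\log\rho\,dS$. With
$f=(1-\rho)_+$, we therefore get from \eqref{test}
$$\Big|\int\Omega\log\rho\,dS\Big|\leq\|f\|_2^{-2}|\langle Tf,f\rangle|+C
\leq\|T\|+C.$$
To justify the use of this $f$, convolve it on the left with a smooth approximate
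identity. This preserves the bound $|f(xy^{-1})-f(x)|\leq\rho(y)$, so dominated
convergence applies. Thus $[\Omega]\leq\|T\|+C$.

Conversely, let $[\Omega]_0<\infty$ and fix $\rho_0\in\NN_0$. For $\rho\in\NN_0$
and $t>0$, the function $\max(\rho,t)$ is uniformly comparable on $\Sigma$ with
$\max(\rho,t\rho_0)\in\NN_0$. So each integral in \eqref{clip} has modulus at most
$[\Omega]_0+C$. By Theorem \ref{t1} the truncations are uniformly bounded. Hence
$T$ is bounded and is their weak limit. As $S_I$ is self-adjoint, Lemma
\ref{reduce} gives $\|T-T^*\|\leq C$. It remains to show that
\begin{equation}\label{sharp}
|\langle Tf,f\rangle|\leq[\Omega]_0+C\qquad(f\in C_0^\infty,\ \|f\|_2=1).
\end{equation}

Take $N=1/\epsilon=2^{m+1}$, so that $I=\{|j|\leq m\}$, and let $v$ be as in
\eqref{u1}. Since $f\in C_0^\infty$, we have
$1-\langle P_j^\theta f,f\rangle\leq C_f2^j$ for $j\leq0$. By \eqref{a}, for each
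coordinate vector $e_i\in\Sigma$,
$$\E\sum_{j=-m}^0\big(1-\langle P_j^{e_i}v,v\rangle\big)\leq C_f.$$
Outside an event of probability at most $C_f/m$, there is therefore for each $i$
some $j\geq-m$ with $\langle P_j^{e_i}v,v\rangle\geq1-c_0$. Lemma \ref{gauge}(2)
then gives $\rho_v(e_i)\leq C/\epsilon$ for all $i$, and hence
$\rho_v\leq C/\epsilon$ on $\Sigma$. In that case the first integral in
\eqref{clip}, with $\rho=\rho_v$, is $O(1)$ because $\int\Omega\,dS=0$. From
\eqref{u1}, \eqref{u2} and \eqref{b} we conclude that
$$|\langle T_{\epsilon,N}f,f\rangle|\leq(1+C_f/m)[\Omega]_0+C.$$
Letting $m\to\infty$ proves \eqref{sharp}.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{t3}$]
Since $1/a\leq1$, every $\rho\in\NN_0$ satisfies $\rho(x+y)\leq\rho(x)+\rho(y)$.
So it belongs to the class $\NN$ of the abelian group $\R^n$ with the dilations
$A_t$. Combine the upper bounds for $\HH$ with the lower bounds for this abelian
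group, where the operator norms are given by Plancherel's theorem.
\end{proof}

\begin{remark}\label{ex}
Suppose that $V_1$ generates the Lie algebra. Given $\rho\in\NN_0$, let $t$ be the
maximum of $\|X\|_1$ on the Euclidean unit sphere of $V_1$, attained at $\xi$. The
bracket inequalities give $\rho\leq Ct$ on $\Sigma$, and a supporting functional at
$\xi$ gives $\rho(\theta)\geq t|\xi\cdot\theta|$. By Theorem \ref{t2}, if $h=1$ and
$\int\Omega\,dS=0$, then $T$ is bounded on $L^2$ as soon as
$$\sup_{\xi\in V_1,\ |\xi|=1}\int_\Sigma|\Omega(\theta)|
\log\frac2{|\xi\cdot\theta|}\,dS(\theta)<\infty.$$
Only frequencies in the first layer appear here.

On the three dimensional Heisenberg group, with points $(z,u)\in\R^2\times\R$ and
$A_t(z,u)=(tz,t^2u)$, this condition holds for
$$\Omega(z,u)=\frac1{|u|\log^2(2/|u|)}-c,\qquad(z,u)\in\Sigma,$$
where $c$ is chosen to make the mean zero. Indeed, the average of
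$\log(2/|\xi\cdot z|)$ over a circle of latitude is $O(\log(2/|z|))$, and $\Omega$
is bounded near the poles. For the abelian law on $\R^3$, however, we may take
$\rho=\max(t|z|,|u|^{1/2})$, and then $\int\Omega\log\rho\,dS\to-\infty$ as
$t\to0$. So this kernel is bounded on $L^2$ for Heisenberg convolution and
unbounded for Euclidean convolution.
\end{remark}

\section{Proof of Theorem 4}

We lift each atom to a free group on which it has unit size. There we use the
following version of the arguments of \cite{DR} and \cite[Section 5]{S}. We write
$f*\tau(x)=\int f(xy^{-1})\,d\tau(y)$, so that $\|f*\tau\|_2\leq\|\tau\|_*\|f\|_2$.

\begin{lemma}\label{lp}
Let $\{\tau_j\}$ be an admissible sequence on a homogeneous group $G$, and let
$1<p<\infty$. Then $f\mapsto\sup_j|f*\tau_j|$ is bounded on $L^p(G)$. If each
$\tau_j$ has integral zero, so is
$f\mapsto\sup_{l\leq m}|\sum_{j=l}^mf*\tau_j|$. The bounds depend only on $G$, $p$
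and the data in the definition of admissibility.
\end{lemma}

\begin{proof}
Let $\Phi\in C_0^\infty(G)$ be a probability density and $\Phi_j=A_{2^j}\Phi$. The
operator $f\mapsto\sup_j|f*\Phi_j|$ is bounded on $L^p$ by the Hardy--Littlewood
theorem. So the first assertion follows from the second, applied to
$\tau_j-\tau_j(G)\Phi_j$. For the second we may restrict $j$ to a finite interval.

Write $\tau_j=\sum_{k\geq0}\tau_j^k$, where $\tau_j^0=\tau_j\Phi_j$ and
$\tau_j^k=\tau_j(\Phi_{j-k}-\Phi_{j-k+1})$ for $k\geq1$. After rescaling by
$A_{2^{-j}}$, the measure $\tau_j^k$ is a smooth function supported in a fixed
compact set, with integral zero, bounded $L^1$ norm and gradient $O(2^{Ck})$.
Moreover,
\begin{equation}\label{pieces}
\|\tau_j^k\|_*\leq C2^{-\alpha k},\qquad
\|(\tau_j^k)^*\tau_{j'}^k\|_*+\|\tau_j^k(\tau_{j'}^k)^*\|_*\leq C2^{Ck-|j-j'|}.
\end{equation}
Fix $k$. Let $U_kf=\sum_jf*\tau_j^k$, and let $M_kf$ be the supremum of the moduli
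of its partial sums over intervals. By the Cotlar--Stein lemma,
$\|U_k\|\leq C(1+k)2^{-\alpha k}$.

Put $\omega_{j,i}=-\tau_j^k\Phi_{j+i}$ for $i>0$ and
$\omega_{j,i}=\tau_j^k(1-\Phi_{j+i})$ for $i\leq0$. Then
$$\sum_{j\geq l}f*\tau_j^k=(U_kf)*\Phi_l+\sum_jf*\omega_{j,l-j},$$
and so
$$M_kf\leq2\sup_l|(U_kf)*\Phi_l|
+2\sum_{i\in\Z}\Big(\sum_j|f*\omega_{j,i}|^2\Big)^{1/2}.$$
We have $\|\omega_{j,i}\|_*\leq t_i=C\min(2^{-\alpha k},2^{Ck-|i|})$, and
\eqref{pieces} gives $\|\omega_{j,i}^*\omega_{j',i}\|_*\leq C2^{Ck-|j-j'|}$. By
Schur's test, the $i$th square function has $L^2$ norm at most
$Ct_i(1+k+|i|)^{1/2}\|f\|_2$. Summing over $i$, we obtain
\begin{equation}\label{m2}
\|M_kf\|_2\leq C(1+k)^{3/2}2^{-\alpha k}\|f\|_2.
\end{equation}

If $\varrho$ is a fixed subadditive homogeneous norm on $G$, then
\begin{multline*}
\sum_j\int_{\varrho(x)>2\varrho(y)}
\big(|\tau_j^k(yx)-\tau_j^k(x)|+|\tau_j^k(xy)-\tau_j^k(x)|\big)\,dx\\
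\leq C\sum_{2^j\geq c\varrho(y)}\min(1,2^{Ck-j}\varrho(y))\leq C(1+k).
\end{multline*}
This is H\"ormander's condition, in both variables, for the $\ell^\infty$-valued
kernel of the partial sums. The vector valued Calder\'on--Zygmund theorem
\cite{GLY} states that an $L^2$ bound and this condition imply $L^p$ bounds for all
$1<p<\infty$, with norm at most $C_p$ times the sum of the two constants. Thus
$\|M_kf\|_p\leq C_p(1+k)\|f\|_p$. Interpolation with \eqref{m2} gives geometric
decay in $k$ for each $p$, and we sum over $k$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{t4}$]
By subadditivity in $\Omega$, we may assume that $\Omega$ is an atom, with center
$\theta_0$ and radius $\kappa$. Let
$$b(x)=\kappa^{-1}\Omega(x')r(x)^{1-\gamma}\mathbf 1_{\{1<r(x)<1+\kappa\}},\qquad
\tilde b(w)=\kappa^nb(\theta_0+\kappa w).$$
Then $|\tilde b|\leq1$, $\int\tilde b=0$, and $\tilde b$ is supported in a fixed
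ball of $\R^n$. On its support, $r_w=r(\theta_0+\kappa w)$ lies in $[1,4]$.

Let $\G$ be the free nilpotent group of step $s$ with generators $X_a$ of weight
$a\in\mathscr A$ and $Y_i$ of weight $a_i$, $1\leq i\leq n$. Define homomorphisms
$\iota_w:\F\to\G$ and $\Pi:\G\to\HH$ by
$$\iota_wX_a=X_a+\sum_{i:\,a_i=a}w_iY_i,\qquad
\Pi X_a=\theta_0^{(a)},\qquad\Pi Y_i=\kappa e_i.$$
They commute with dilations, and $\Pi\iota_w\Gamma(t)=A_t(\theta_0+\kappa w)$. The
measures
$$\tau_j=\int\tilde b(w)\,\iota_w(A_{1/r_w}\sigma_j)\,dw$$
have integral zero. In polar coordinates we see that
$\Pi\tau_j=L(x)\psi(2^{-j}r(x))\,dx$.

We claim that $\{\tau_j\}$ is admissible, uniformly in the atom. Only the smoothing
property needs proof. Fix $0\leq\zeta\in C_0^\infty(\R^n)$ equal to $1$ on the ball
that supports $\tilde b$. The measure $\Theta=\int\zeta(w)\,\iota_w\phi\,dw$ does not
depend on the atom, and it is smoothing by Lemma \ref{smooth} applied to
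$(w,x)\mapsto\iota_wx$. By Lemma \ref{reduce},
$$\|(A_{2^{-j}/r_w}\sigma_j)(1-\phi_{-m})\|_*\leq C2^{-\alpha m}\qquad(m\geq0).$$
Let $\pi$ be any unitary representation of $\G$. Since
$0\leq\pi(\iota_w\phi_{-m})\leq1$, the Cauchy--Schwarz inequality gives, for every
vector $u$,
\begin{align*}
\|\pi(A_{2^{-j}}\tau_j)u\|
&\leq C2^{-\alpha m}\|u\|+C\int\zeta(w)\|\pi(\iota_w\phi_{-m})u\|\,dw\\
&\leq C2^{-\alpha m}\|u\|+C\langle\pi(A_{2^{-m}}\Theta)u,u\rangle^{1/2}.
\end{align*}
Take $u=(\pi(x)-1)u'$ with $\|u'\|=1$. After decreasing $\alpha$ if necessary, the
right side is at most $C2^{-\alpha m}+C(2^{Cm}|x|)^{\alpha/2}$. A suitable choice of
$m$ bounds this by a positive power of $|x|$. The same argument applies to
$\tau_j^*$, which proves the claim.

Replacing $\Omega$ and $h$ by $|\Omega|$ and $|h|$ gives in the same way an admissible
sequence $\{\tau_j^+\}$ with $\Pi\tau_j^+=|L|\psi(2^{-j}r)\,dx$. Comparing sharp and
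smooth truncations, we have
$$T_*f\leq\sup_{l\leq m}\Big|\sum_{j=l}^mf*\Pi\tau_j\Big|
+C\sup_j|f|*\Pi\tau_j^+ .$$
Lemma \ref{lp} bounds the corresponding operators on $L^p(\G)$. These bounds pass to
$\HH$ by transference \cite{CW}. Namely, restrict $j$ to a finite interval, apply the
inequality on $\G$ to $y\mapsto f(x\,\Pi y)\mathbf 1_{\{\varrho(y)\leq R\}}$, integrate
its $p$th power over $x\in\HH$, divide by the volume of $\{\varrho\leq R\}$, and let
$R\to\infty$. The resulting constant is independent of the atom, and the theorem
follows.
\end{proof}

\end{document}
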